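\documentclass[reqno, 11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\mult}{\operatorname{mult}}
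\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[A positivity theorem for quantum periods]{A positivity theorem for quantum periods\\ and the non-nilpotence of Seidel maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every coefficient of the quantum period of a Fano manifold is the equivariant multiplicity of a cone of polynomial curves.
The coefficients are therefore nonnegative, and they are positive exactly in the classes of free rational curves.
We bound them from below by a formula which is exact for toric manifolds.
It follows that quantum multiplication by the first Chern class has a positive eigenvalue on every Fano manifold.
For a K-semistable Fano $n$-fold of Picard rank one this eigenvalue is at least $n+1$, which is the inequality conjectured by Galkin.
Finally, we show that the Seidel map of a monotone negative line bundle over a Fano manifold is never nilpotent, so that its symplectic cohomology is never zero.
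\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a \emph{Fano manifold}: a connected smooth complex projective variety of dimension $n\ge1$ whose first Chern class $c_1$ is ample.

Ritter showed that the symplectic cohomology of a negative line bundle is the direct limit of the Seidel map \cite{Seidel} of the fibre rotation \cite{Ritter14}.
Liebenschutz-Jones lifted this description to $S^1$-equivariant symplectic cohomology and worked it out for the tautological bundle over projective space \cite{LJ}.
The first thing one wants to know about such a limit is whether it vanishes, that is, whether the Seidel map is nilpotent.
For monotone bundles over toric bases it is not \cite{RS}.
For a general Fano base, one meets a basic question about the base itself: can quantum multiplication by $c_1$ be nilpotent?
One nonzero Gromov--Witten invariant does not rule this out.
We need infinitely many, with a lower bound on their growth.

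We obtain them from a positivity theorem.
For $\beta\in H_2(F;\Z)$, write $d(\beta)=c_1\cdot\beta$.
When $d(\beta)\ge2$, set
\begin{equation}\label{eqn:period}
G_\beta=\int_{[\Mbar_{0,1}(F,\beta)]^{\vir}}\psi^{d(\beta)-2}\,\ev^*(\pt).
\end{equation}
Set $G_0=1$, and $G_\beta=0$ for the remaining classes.
The series $\sum_\beta G_\beta t^{d(\beta)}$ is the \emph{quantum period} of $F$.
A nonconstant map $u:\PP^1\to F$ is \emph{free} if $u^*TF$ is globally generated, and a class is \emph{free} if it is represented by a free map.

\begin{theorem}[Positivity]\label{thm:positivity}
For every Fano manifold and every class $\beta\ne0$, we have $G_\beta\ge0$.
The inequality is strict if and only if $\beta$ is free.
\end{theorem}

In particular, the set of free classes is constant in smooth families of Fano manifolds.
Theorem~\ref{thm:positivity} follows from an exact formula for $G_\beta$ (Theorem~\ref{thm:multiplicity}), which also yields an explicit lower bound (Proposition~\ref{prop:factorials}).

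Let $q:H_2(F;\Z)\to\R_{>0}$ be a homomorphism, and let $\ast_q$ be the small quantum product in which the class $\beta$ has weight $q(\beta)$.
Set
\begin{equation}\label{eqn:T}
G_d(q)=\sum_{d(\beta)=d}q(\beta)\,G_\beta,\qquad T(q)=\limsup_{d\to\infty}\big(d!\,G_d(q)\big)^{1/d}.
\end{equation}
For the trivial homomorphism $q=1$, we write $G_d$, $T$ and $\ast$.

\begin{theorem}\label{thm:eigenvalue}
For every Fano manifold and every $q$, the number $T(q)$ is a positive eigenvalue of $c_1\ast_q$.
Moreover $T\ge d_{\min}\ge2$, where $d_{\min}$ is the least value of $d(\beta)$ on free classes.
\end{theorem}

Galkin conjectured that the spectral radius of $c_1\ast$ is at least $n+1$, with equality only for $\PP^n$ \cite{Galkin}.
This has been checked in families of examples such as Grassmannians \cite{ESSSW}, but Hu, Ke, Li and Su found toric counterexamples \cite{HKLS}.
Our next theorem shows that the inequality is a consequence of stability.
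The \emph{canonical extension} of $F$ is the extension of $TF$ by $\cO_F$ with class $c_1\in H^1(F,\Omega_F)$.

\begin{theorem}[Galkin's inequality]\label{thm:galkin}
If the canonical extension is slope semistable with respect to some free class, then $T\ge n+1$.
Thus $c_1\ast$ has a real eigenvalue $\ge n+1$ in each of the following cases.
\begin{enumerate}
\item $F$ has Picard rank one and is K-semistable (for example, K\"ahler--Einstein).
\item $F$ has Picard rank one and Fano index one.
\item $F$ is K-semistable, and a positive multiple of $c_1^{n-1}$ is numerically equivalent to a free class.
\end{enumerate}
\end{theorem}

We then return to Seidel maps.
Let $L$ be an ample line bundle with $c_1=\kappa\,c_1(L)$ for some $\kappa>1$.
These are the bundles for which the total space $E$ of $L^{-1}$ is monotone.

\begin{theorem}\label{thm:SH}
For every Fano manifold and every such $L$, the quantum Seidel map of the fibre rotation of $E$ is not nilpotent.
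Hence $SH^*(E)\ne0$, with coefficients in characteristic zero.
\end{theorem}

Quantum periods are the invariants used to match Fano manifolds with their mirrors \cite{CCGGK}.
Their nonnegativity can be read off whenever they equal the period of a Laurent polynomial with positive coefficients.
Many have been computed, including those of all Fano threefolds \cite{CCGK}, and Tonkonog related them to the disc potentials of monotone Lagrangian tori \cite{Tonkonog}.
To our knowledge, neither nonnegativity nor the existence of a nonzero eigenvalue was known for all Fano manifolds.
A positive eigenvalue is predicted by Conjecture~$\cO$ of Galkin, Golyshev and Iritani \cite{GGI}.
That conjecture is false as originally stated, and the number $T$ is the \emph{A-model conifold value} introduced in \cite{GHIKLS} to correct it.

Our proof uses Givental's morphism from the graph space to a space of polynomials \cite{Givental96}.
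For flag manifolds, Braverman identified the $J$-function with equivariant volumes of spaces of based quasimaps \cite{Braverman}, and Theorem~\ref{thm:multiplicity} extends one component of this to arbitrary Fano manifolds.
Working at a very general point, where all rational curves are free, is the idea behind the theorem of Koll\'ar and Ruan that uniruled manifolds have a nonzero invariant \cite{KollarECM, Ruan}.
The new steps are a dimension estimate which removes the reducible curves in \emph{every} degree, and the lower bound for the resulting multiplicity.

We do not prove that $T$ is a simple eigenvalue, and it need not be the spectral radius \cite{GHIKLS}.
We also do not treat the case of equality in Galkin's conjecture, and we have not been able to remove the hypothesis on free classes from Theorem~\ref{thm:galkin}(3).

\subsection{Outline}
Section~\ref{sec:overview} explains the idea of the proof, and Section~\ref{sec:background} collects the standard results we use.
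We prove Theorem~\ref{thm:positivity} in Section~\ref{sec:cone}, Theorems~\ref{thm:eigenvalue} and~\ref{thm:galkin} in Section~\ref{sec:eigenvalues}, and Theorem~\ref{thm:SH} in Section~\ref{sec:SH}.
Section~\ref{sec:examples} contains examples.

\section{Overview}\label{sec:overview}

\subsection{Background}
The quantum Seidel map counts holomorphic sections of a clutching bundle over $\PP^1$.
Its equivariant version also keeps track of the rotation of $\PP^1$ \cite[Section~7]{LJ}.
For the fibre rotation of $E$, the sections have no room to leave the zero section.
The situation is reversed for the inverse rotation.
A section of the clutching bundle of its $e$-th power is a map $u:\PP^1\to F$ together with a section of $u^*L^{-1}\otimes\cO(e)$.
Once the zero section of $E$ is contracted, this becomes a polynomial curve of degree at most $e$ in the affine cone over $F$.

\subsection{Polynomial curves}
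Fix the leading coefficient of such a polynomial curve.
The rotation of $\PP^1$ then acts on the other coefficients with positive weights, so the polynomial curves form an affine cone.
Equivariant localisation expresses $G_\beta$ as the integral of $1$ over a virtual class on this cone.

If the leading coefficient is very general, then the curves with bubbles sweep out a subset whose dimension is less than the virtual dimension.
This holds however badly the bubbles are obstructed, because the cone only records their positions.
The virtual class is therefore the fundamental class of a subvariety, and the integral measures the growth of its coordinate ring.
This gives positivity.

To estimate the growth, we find algebraically independent functions of small weight.
They are the jets of the curve at infinity, and the number of independent jets of each order is governed by the splitting type of the canonical extension along the curve.
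The bound is best when the splitting is balanced, and this is where stability enters.

\section{Quantum theory}\label{sec:background}

\subsection{Free curves}\label{sec:free}
Call $x\in F$ \emph{good} if every nonconstant map $\PP^1\to F$ through $x$ is free.
We use the following facts from \cite[II.3, IV.3, V.2]{KollarBook}.
\begin{itemize}
\item Every point outside a countable union of proper closed subsets is good.
\item A free class has $d(\beta)\ge2$.
\item The free maps form a smooth open subset of $\Hom(\PP^1,F)$, on which evaluation at a point of $\PP^1$ is smooth. The free maps of class $\beta$ with $u(\infty)=x$ are unobstructed and form a smooth scheme of dimension $d(\beta)$.
\item A general deformation of a free map avoids any given closed subset of codimension at least two.
\item There is a map $u$ for which $u^*TF$ is ample.
\end{itemize}
In particular, every nonempty open set of free maps contains a map through a good point.

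\subsection{The quantum differential equation}\label{sec:QDE}
We work in even cohomology with complex coefficients.
Let $N$ act on $H^{2k}(F)$ as multiplication by $k$, and let $C$ be the operator $c_1\ast_q$.
Define $M(t)$ by
\begin{equation}\label{eqn:M}
(M(t)\phi,\phi')=(\phi,\phi')+\sum_{\beta\ne0}q(\beta)\,t^{d(\beta)}\Big\langle\phi,\frac{\phi'}{1-\psi}\Big\rangle_{0,2,\beta},
\end{equation}
where $(\cdot,\cdot)$ is the Poincar\'e pairing.
Then $t^{c_1}M(t)$ is Givental's fundamental solution \cite{Givental96} (see also \cite[Section~2.4]{Iritani}).
It satisfies $t\partial_t(t^{c_1}M)=t^{c_1}M\,C(t)$, where $C(t)$ is quantum multiplication by $c_1$ with weights $q(\beta)t^{d(\beta)}$.
By the grading, $C(t)=t^{1-N}Ct^{N}$.
Hence $Y(t)=t^{c_1}M(t)\,t^{-N}$ satisfies
\begin{equation}\label{eqn:QDE}
t\partial_tY=Y\,(tC-N).
\end{equation}
The \emph{$J$-function} is $J(t)=M(t)1$.
By the string equation, its component in $H^0(F)$ is $\sum_dG_d(q)\,t^d$.

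\subsection{Equivariant multiplicities}\label{sec:mult}
Let $W$ be a representation of $\C^*$ with positive weights, and grade $\C[W]$ by giving each linear coordinate its weight.
Let $K\subset W$ be a reduced invariant closed subset of pure dimension $d$.
Its \emph{equivariant multiplicity} is
\begin{equation}\label{eqn:mult}
\mult(K)=\lim_{t\to1^-}(1-t)^d\sum_{m\ge0}\dim\C[K]_m\,t^m .
\end{equation}
This is a sum of positive rational numbers, one for each irreducible component.
If $z$ is the equivariant parameter, then
\begin{equation}\label{eqn:multclass}
[K]=\mult(K)\,z^{-d}\,[0]
\end{equation}
in the equivariant Chow group of $W$ with $z$ inverted \cite[Section~4]{Brion}.

\begin{lemma}\label{lem:independent}
Suppose that homogeneous functions $f_1,\dots,f_d$ of positive weights $w_1,\dots,w_d$ are algebraically independent on $K$.
Then $\mult(K)\ge1/(w_1\cdots w_d)$.
\end{lemma}

\begin{proof}
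The series in \eqref{eqn:mult} dominates $\prod_i(1-t^{w_i})^{-1}$ coefficient by coefficient.
\end{proof}

\section{The cone of based curves}\label{sec:cone}

\subsection{Definition}\label{sec:conedef}
Choose very ample line bundles $L_1,\dots,L_s$, with $s\ge1$, and the corresponding embeddings $F\subset\PP(V_i)$.
Let $\widehat F\subset\prod_i(V_i\setminus0)$ be the preimage of $F\subset\prod_i\PP(V_i)$.
It is a $(\C^*)^s$-bundle over $F$.
Its tangent bundle descends to a subbundle $\cE\subset\bigoplus_iV_i\otimes L_i$ on $F$, which fits into the Atiyah sequence
\begin{equation}\label{eqn:atiyah}
0\to\cO_F^{\oplus s}\to\cE\to TF\to0 .
\end{equation}
The extension classes are the $c_1(L_i)$, up to a common nonzero scalar.
If $s=1$ and $L_1$ is a power of the anticanonical bundle, then $\cE$ is the canonical extension.

Fix a good point $x\in F$ and a lift $(\hat x_i)\in\widehat F$.
Fix an effective class $\beta\ne0$, and write $d=d(\beta)$ and $e_i=L_i\cdot\beta$.
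Let $\zeta$ be the coordinate on $\PP^1$.
Let $W$ be the space of $s$-tuples of polynomials
\begin{equation}\label{eqn:W}
\hat x_i\,\zeta^{e_i}+v_{i,1}\,\zeta^{e_i-1}+\dots+v_{i,e_i},\qquad v_{i,j}\in V_i .
\end{equation}
We regard $W$ as a vector space with coordinates $v_{i,j}$, and let $\C^*$ act on $v_{i,j}$ with weight $j$.
Up to normalising the leading coefficients, this is the action induced by the rotation of $\PP^1$.

Let $\cH_\beta$ be the space of maps $u:\PP^1\to F$ of class $\beta$ with $u(\infty)=x$.
Since $x$ is good, $\cH_\beta$ is empty or smooth of dimension $d$.
Each $u\in\cH_\beta$ has a unique lift $\tilde u\in W$ with $\tilde u(\zeta)\in\widehat F$ for all $\zeta\in\C$.
The \emph{cone of based curves} $K_\beta\subset W$ is the closure of the set of these lifts.
It is invariant, and it is empty or of pure dimension $d$.

\begin{theorem}\label{thm:multiplicity}
We have $G_\beta=\mult(K_\beta)$.
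\end{theorem}

\subsection{The graph space}
Let $\cG=\Mbar_{0,0}(F\times\PP^1,(\beta,1))$, which has virtual dimension $n+d$.
A point of $\cG$ consists of a \emph{main component}, which is the graph of a map $u:\PP^1\to F$, and of trees of bubbles over distinct points $\zeta_1,\dots,\zeta_r$.
The trees have nonzero classes $\gamma_1,\dots,\gamma_r$.

Givental's morphism \cite{Givental96}, \cite[Lemma~2.6]{LLY} is an equivariant morphism
\[
\mu:\cG\to\prod_i\PP\big(V_i\otimes H^0(\PP^1,\cO(e_i))\big).
\]
Its $i$-th component is the vector of polynomials defining $u$, multiplied by $\prod_k(\zeta-\zeta_k)^{L_i\cdot\gamma_k}$.
The space $W$ is locally closed in the target, and $\cG_x=\mu^{-1}(W)$ consists of the stable maps with no bubble over $\infty$ and with $u(\infty)=x$.
The morphism $\mu:\cG_x\to W$ is proper.
Restricting $[\cG]^{\vir}$ to the open set with no bubble over $\infty$, and imposing $u(\infty)=x$, gives an equivariant class $[\cG_x]^{\vir}$ of dimension $d$.
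On the open subset $\cH_\beta\subset\cG_x$ it is the fundamental class.

\begin{lemma}\label{lem:dimension}
The closed subset $Z=\mu(\cG_x\setminus\cH_\beta)$ of $W$ has dimension less than $d$.
\end{lemma}

\begin{proof}
Let $B\subset F$ be the union of the rational curves of anticanonical degree one.
These curves form a bounded family, so $B$ is closed.
They are not free, so $x\notin B$.

A point of $Z$ is determined by the main component $u$, the classes $\gamma_1,\dots,\gamma_r$ with $r\ge1$, and the points $\zeta_1,\dots,\zeta_r$.
There are finitely many possibilities for the classes, so we may fix them.
Let $\beta'$ be the class of $u$.
Then $d=d(\beta')+\sum_kd(\gamma_k)$, and each $d(\gamma_k)\ge1$ because $F$ is Fano.

The map $u$ passes through the good point $x$, so it is constant or free.
In both cases it varies in a family of dimension $d(\beta')$.

If $d(\gamma_k)=1$, then the $k$-th tree has a single nonconstant component, of degree one, and hence $u(\zeta_k)\in B$.
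The set $u^{-1}(B)$ is finite because $u(\infty)\notin B$.
So $\zeta_k$ has finitely many possible values once $u$ is given.
If $d(\gamma_k)\ge2$, then $\zeta_k$ contributes at most one parameter.
In both cases $\zeta_k$ contributes at most $d(\gamma_k)-1$ parameters.
The total is at most
\[
d(\beta')+\sum_{k=1}^r\big(d(\gamma_k)-1\big)=d-r<d. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multiplicity}]
Every point of $Z$ has a component which vanishes at some $\zeta\in\C$.
So $Z$ is disjoint from $\mu(\cH_\beta)$, and $\mu(\cG_x)=K_\beta\cup Z$.
The morphism $\mu$ is injective on $\cH_\beta$, and therefore maps each component of $\cH_\beta$ birationally to a component of $K_\beta$.
Hence the classes $\mu_*[\cG_x]^{\vir}$ and $[K_\beta]$ in $A_d^{\C^*}(K_\beta\cup Z)$ agree on the complement of $Z$.
Their difference comes from $A^{\C^*}_d(Z)$, which vanishes by Lemma~\ref{lem:dimension}.
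Thus
\begin{equation}\label{eqn:push}
\mu_*[\cG_x]^{\vir}=[K_\beta].
\end{equation}

We now compute the left-hand side by virtual localisation \cite{GP}.
A fixed point of $\cG_x$ has constant main component and a single tree, over $\zeta=0$.
So the fixed locus is the fibre of $\ev:\Mbar_{0,1}(F,\beta)\to F$ over $x$.
Its virtual normal bundle has Euler class $z(z-\psi)$, where the two factors come from moving and from smoothing the node \cite{Givental96}.
The fixed locus maps to $0\in W$, so
\[
\mu_*[\cG_x]^{\vir}=\left(\int_{[\Mbar_{0,1}(F,\beta)]^{\vir}}\frac{\ev^*(\pt)}{z(z-\psi)}\right)[0]=G_\beta\,z^{-d}\,[0].
\]
Compare this with \eqref{eqn:push} and \eqref{eqn:multclass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
If $\beta$ is not effective, then $G_\beta=0$ and $\beta$ is not free.
Otherwise $G_\beta=\mult(K_\beta)$, which is nonnegative, and is positive exactly when $\cH_\beta$ is nonempty.
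If $\beta$ is not free, then $\cH_\beta$ is empty.
If $\beta$ is free, then we can choose the good point $x$ on a curve of class $\beta$.
\end{proof}

\subsection{A lower bound}

\begin{proposition}\label{prop:factorials}
Let $u:\PP^1\to F$ be a map of class $\beta\ne0$ through a good point, and write $u^*\cE\cong\bigoplus_{a=1}^{n+s}\cO(b_a)$.
Then $b_a\ge0$, $\sum_ab_a=d(\beta)$, and
\begin{equation}\label{eqn:factorials}
G_\beta\ge\frac{1}{b_1!\cdots b_{n+s}!}.
\end{equation}
\end{proposition}

\begin{proof}
The first two statements follow from \eqref{eqn:atiyah}, since $u$ is free.
Reparametrise $u$ so that $x=u(\infty)$ is good, and use this point to define $K_\beta$.

A tangent vector to $W$ is a tuple of polynomials of degrees less than $e_i$.
Equivalently, it is a section of $u^*(\bigoplus_iV_i\otimes L_i)$ which vanishes at $\infty$.
Every point of $K_\beta$ takes its values in the closure of $\widehat F$.
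So a tangent vector to $K_\beta$ at $\tilde u$ is tangent to $\widehat F$ at $\tilde u(\zeta)$ for all $\zeta\in\C$, and
\[
T_{\tilde u}K_\beta\subset H^0\big(u^*\cE(-\infty)\big).
\]
The right-hand side has dimension $\sum_ab_a=d=\dim K_\beta$.
Hence the inclusion is an equality, and $\tilde u$ is a smooth point of $K_\beta$.

Filter this tangent space by the subspaces $U_j=H^0(u^*\cE(-j\infty))$ for $j\ge1$.
The quotient $U_j/U_{j+1}$ has dimension $r_j=\#\{a:b_a\ge j\}$.
A vector lies in $U_j$ exactly when its coordinates of weight less than $j$ vanish.
So we can choose $r_j$ linear functions of weight $j$ on $W$ which form a basis of the dual of $U_j/U_{j+1}$.
Taken together over all $j$, these are $d$ functions whose differentials are a basis of the cotangent space at $\tilde u$.
They are therefore algebraically independent on $K_\beta$.
The product of their weights is $\prod_jj^{r_j}=\prod_ab_a!$.
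Now apply Lemma~\ref{lem:independent} and Theorem~\ref{thm:multiplicity}.
\end{proof}

\section{Eigenvalues}\label{sec:eigenvalues}

\subsection{Growth of the quantum period}

\begin{lemma}\label{lem:entropy}
In the situation of Proposition~\ref{prop:factorials}, write $d=d(\beta)$.
Then
\begin{equation}\label{eqn:entropy}
T(q)\ \ge\ q(\beta)^{1/d}\prod_{b_a>0}\Big(\frac{d}{b_a}\Big)^{b_a/d}\ \ge\ q(\beta)^{1/d}\,\frac{d}{\max_ab_a}.
\end{equation}
\end{lemma}

\begin{proof}
Compose $u$ with a map $\PP^1\to\PP^1$ of degree $k$.
The result has class $k\beta$ and splitting type $(kb_a)$.
By Theorem~\ref{thm:positivity}, we may discard the other terms of $G_{kd}(q)$, so Proposition~\ref{prop:factorials} gives
\[
(kd)!\,G_{kd}(q)\ge q(\beta)^k\frac{(kd)!}{\prod_a(kb_a)!}.
\]
Take $kd$-th roots and apply Stirling's formula.
The second inequality in \eqref{eqn:entropy} holds because $\sum_ab_a=d$.
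\end{proof}

The step from nonnegativity to an eigenvalue is an application of Pringsheim's theorem, as in the discussion of the conifold value in \cite{GHIKLS}.

\begin{proof}[Proof of Theorem~\ref{thm:eigenvalue}]
Lemma~\ref{lem:entropy} shows that $T(q)>0$.

Let $y(t)$ be the linear functional $\phi\mapsto(Y(t)\phi,\pt)$.
For $\phi\in H^{2k}(F)$, we have $y(t)\phi=t^{-k}(M(t)\phi,\pt)$.
By dimension, only classes with $d(\beta)>k$ contribute to \eqref{eqn:M} when $\phi'=\pt$.
So $y=\sum_{m\ge0}y_mt^m$ is a power series, and $y_m(1)=G_m(q)$.
Equation \eqref{eqn:QDE} says that $y_0N=0$ and $y_m(m+N)=y_{m-1}C$.

Put $h_m=m!\,y_m$ and $h=\sum_mh_mt^m$.
Then $h_m(m+N)=m\,h_{m-1}C$.
Since $N$ is diagonalisable with nonnegative eigenvalues, $h_m$ grows at most exponentially.
So $h$ converges near $0$, and $T(q)$ is finite.
The recursion is equivalent to
\begin{equation}\label{eqn:borel}
(t\partial_th)(1-tC)=h\,(tC-N).
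\end{equation}
Thus $h$ continues analytically along any path which avoids $0$ and the reciprocals of the eigenvalues of $C$.

The series $h(t)(1)=\sum_dd!\,G_d(q)\,t^d$ has radius of convergence $1/T(q)$, and its coefficients are nonnegative by Theorem~\ref{thm:positivity}.
By Pringsheim's theorem it is singular at $t=1/T(q)$.
Suppose $T(q)$ were not an eigenvalue of $C$.
Choose a path from a small nonzero value of $t$ to $1/T(q)$ which avoids the singular points of \eqref{eqn:borel} and which lies in the open disc of convergence except for its endpoint.
Continuing $h$ along this path extends $h(t)(1)$ across $1/T(q)$.
This is a contradiction.

It remains to prove $T\ge d_{\min}$.
A general free map $u$ of degree $d=d_{\min}$ is an immersion with
\[
u^*TF\cong\cO(2)\oplus\cO(1)^{\oplus(d-2)}\oplus\cO^{\oplus(n-d+1)},
\]
where the first summand is $T\PP^1$ \cite[IV.2.9]{KollarBook}.
We may take $u$ through a good point.
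Take $s=1$.
The preimage of $T\PP^1$ in $u^*\cE$ is an extension of $\cO(2)$ by $\cO$, and it is not split because $L_1$ has nonzero degree on $u$.
So it is $\cO(1)^{\oplus2}$, and all the $b_a$ are at most $1$.
Now apply Lemma~\ref{lem:entropy}.
\end{proof}

\subsection{Balanced curves}
To improve the bound, we need curves on which $\cE$ is as balanced as its subsheaves allow.
For a free class $\beta$, set
\[
\mu_{\max}(\cE,\beta)=\sup_{0\ne\cF\subset\cE}\frac{c_1(\cF)\cdot\beta}{\rank\cF}.
\]
The bundle $\cE$ is semistable with respect to $\beta$ when this equals $d(\beta)/(n+s)$.

The next two lemmas are variants of known results, and we include proofs.
The first uses a gluing argument of Koll\'ar \cite{KollarPi1}.
The second is the Grauert--M\"ulich argument, which was developed for free rational curves by Lehmann and Riedl \cite{LR}.

\begin{lemma}\label{lem:irreducible}
Let $\beta$ be a free class.
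For some $\delta\ge1$, there is a component $\cH$ of the space of free maps of class $\delta\beta$ such that the general fibre of $\ev_0:\cH\to F$, $u\mapsto u(0)$, is irreducible.
\end{lemma}

\begin{proof}
Let $\cM_\gamma\subset\Mbar_{0,1}(F,\gamma)$ be the open substack of stable maps whose nonconstant components are all free.
For such a map $f$, with marked point $p$, we have $H^1(f^*TF(-p))=0$.
So $\ev:\cM_\gamma\to F$ is smooth, and the maps with irreducible domain are dense in $\cM_\gamma$.

Let $\cM^1,\dots,\cM^\delta$ be the irreducible components of the geometric generic fibre of $\cM_\beta\to F$.
The Galois group of $\C(F)$ permutes them.
We claim that the geometric generic fibre of $\cM_{\delta\beta}\to F$ has a Galois-invariant component.
This is clear if $\delta=1$.
Otherwise, attach one stable map from each $\cM^i$, at its marked point, to a contracted curve with $\delta+1$ marked points.
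This defines a morphism from $\Mbar_{0,\delta+1}\times\prod_i\cM^i$ to the geometric generic fibre of $\cM_{\delta\beta}$.
Its image is irreducible and Galois-invariant.
The fibre is smooth, so the image lies in a unique component, which is then also Galois-invariant.

Hence some component $\cM$ of $\cM_{\delta\beta}$ has irreducible general fibre over $F$.
Let $\cH$ be the space of maps $u$ such that $(\PP^1,0,u)$ lies in $\cM$.
It is a torsor over a dense open substack of $\cM$ under the connected group $\operatorname{Aut}(\PP^1,0)$, so it has the required property.
\end{proof}

\begin{lemma}\label{lem:GM}
Let $\cH$ be a component of the space of free maps of class $\gamma$ such that the general fibre of $\ev_0$ is irreducible.
Let $b_1\ge\dots\ge b_{n+s}$ be the splitting type of $u^*\cE$ for general $u\in\cH$.
Then $b_1\le\mu_{\max}(\cE,\gamma)+n+s$.
\end{lemma}

\begin{proof}
Let $k$ be the first index with $b_k-b_{k+1}\ge2$, or let $k=n+s$ if there is none.
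Then $b_1\le(b_1+\dots+b_k)/k+n+s$.
So it is enough to find a subsheaf $\cF\subset\cE$ of rank $k$ with $c_1(\cF)\cdot\gamma=b_1+\dots+b_k$.
If $k=n+s$, take $\cF=\cE$.

Otherwise, shrink $\cH$ to the open set on which the splitting type is the general one.
This set is invariant under $\operatorname{Aut}(\PP^1)$.
Let $\ev:\cH\times\PP^1\to F$ be the evaluation map.
The first $k$ summands form a subbundle $\cS\subset\ev^*\cE$, and so define a morphism $g$ over $F$ from $\cH\times\PP^1$ to the Grassmann bundle of $\cE$.
The derivative of $g$ along the fibres of $\ev$ is a homomorphism
\[
\ker(d\ev)\to\mathcal{H}om(\cS,\ev^*\cE/\cS).
\]
On the curve $\{u\}\times\PP^1$, restrict it to the kernel of $H^0(u^*TF)\otimes\cO\to u^*TF$.
This kernel is a sum of copies of $\cO(-1)$, whereas the target is a sum of line bundles of degree at most $-2$.
So the restriction vanishes.

It follows that $u\mapsto g(u,0)$ has zero derivative along the fibres of $\ev_0$.
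The general fibre is smooth and irreducible, so this map descends to a rational section of the Grassmann bundle.
Let $\cF\subset\cE$ be the corresponding saturated subsheaf.
By invariance under $\operatorname{Aut}(\PP^1)$, we have $\cS=\ev^*\cF$ on a dense open subset of $\cH\times\PP^1$.
The sheaf $\cF$ is a subbundle outside a set of codimension two, which a general $u$ avoids.
For such $u$, we obtain $u^*\cF=\cO(b_1)\oplus\dots\oplus\cO(b_k)$.
\end{proof}

\begin{proposition}\label{prop:slope}
For every free class $\beta$, we have $T\ge d(\beta)/\mu_{\max}(\cE,\beta)$.
\end{proposition}

\begin{proof}
Every positive multiple of $\beta$ is free.
So Lemma~\ref{lem:irreducible} provides components $\cH$ as in Lemma~\ref{lem:GM}, of class $m\beta$, for arbitrarily large $m$.
Choose $u\in\cH$ with the general splitting type and through a good point.
Lemmas~\ref{lem:entropy} and~\ref{lem:GM} give
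\[
T\ge\frac{m\,d(\beta)}{m\,\mu_{\max}(\cE,\beta)+n+s}.
\]
Let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galkin}]
Take $s=1$ and let $L_1$ be a power of the anticanonical bundle, so that $\cE$ is the canonical extension.
The first statement is then Proposition~\ref{prop:slope}, and $T$ is an eigenvalue by Theorem~\ref{thm:eigenvalue}.

The canonical extension of a K-semistable Fano manifold is slope semistable with respect to $c_1^{n-1}$.
This is due to Tian in the K\"ahler--Einstein case \cite{Tian} and to Li in general \cite{Li}.
It proves (3).
In Picard rank one, all curve classes are numerically proportional, so (1) is a special case of (3).

For (2), choose $u$ with $u^*TF$ ample.
The pullback of \eqref{eqn:atiyah} is not split, so $u^*\cE^\vee$ has no sections, and $u^*\cE$ is ample.
Let $\cF\subset\cE$ be a saturated subsheaf with $0<\rank\cF<n+1$.
After deforming $u$, the sheaf $\cE/\cF$ is locally free along $u$, and so has positive degree there.
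Since $c_1$ generates the Picard group, $c_1(\cE/\cF)=a\,c_1$ for an integer $a\ge1$.
Thus $c_1(\cF)=(1-a)c_1$ has nonpositive degree, and $\cE$ is semistable with respect to every free class.
\end{proof}

\section{Seidel maps on negative line bundles}\label{sec:SH}

Let $L$, $\kappa$ and $E$ be as in Theorem~\ref{thm:SH}, and identify $H^*(E)$ with $H^*(F)$.
Write $\ell=c_1(L)$, so that $c_1(E)=(\kappa-1)\ell$.
For an effective class $\beta\ne0$, write
\[
e=\ell\cdot\beta,\qquad d=d(\beta)=\kappa e,\qquad m=d-e=c_1(E)\cdot\beta .
\]
These are positive integers, and each determines the other two.

We use two results.
The first is Ritter's theorem \cite{Ritter14, Ritter16}.
The quantum Seidel map of the fibre rotation is quantum multiplication by $\ell$, up to a unit of the Novikov ring, and $SH^*(E)$ is the quotient of $QH^*(E)$ by the generalised kernel of this map.
Since $E$ is monotone, the grading allows us to test nilpotence after setting the Novikov variable equal to $1$.
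It is therefore enough to show that $C_E=c_1(E)\ast$ is not nilpotent on $H^*(E;\C)$.

The second is the quantum Lefschetz theorem for a concave line bundle \cite{CG, CCIT}.
As usual, we identify the Gromov--Witten invariants of $E$ with the twisted invariants of $F$.
Write the $J$-function of $F$ at $q=1$ as $1+\sum_\beta t^{d(\beta)}J_\beta$.
The theorem gives
\begin{equation}\label{eqn:lefschetz}
J_E(t)=1+\sum_{\beta\ne0}t^{m}\,J_\beta\prod_{j=0}^{e-1}(-\ell-j).
\end{equation}
No mirror transformation is needed.
Indeed, when the parameter $z$ is restored, the term of class $\beta$ has order $z^{e-1-d}$, and $e-1-d\le-2$.

\begin{proof}[Proof of Theorem~\ref{thm:SH}]
The component of $J_\beta$ in $H^0(F)$ is $G_\beta$.
So the component of \eqref{eqn:lefschetz} in $H^2$ is $\ell\sum_ma_mt^m$, where
\[
a_m=(-1)^e\,(e-1)!\,G_d .
\]
Since $d=m+e$, we have $m!\,|a_m|\ge d!\,G_d/(2^de)$.
The ratio $d/m$ is constant, and $T>0$ by Theorem~\ref{thm:eigenvalue}.
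Therefore
\begin{equation}\label{eqn:growth}
\limsup_{m\to\infty}\big(m!\,|a_m|\big)^{1/m}>0 .
\end{equation}

Suppose that $C_E$ is nilpotent.
The constructions of Section~\ref{sec:QDE} apply to $E$, because its evaluation maps are proper.
They give a solution $Y_E$ of $t\partial_tY_E=Y_E(tC_E-N)$ with $Y_E(t)1=t^{c_1(E)}J_E(t)$.
The power series $J_E$ is entire, because this equation is regular singular at $0$ and has no other singular point in $\C$.

Given $\epsilon>0$, choose a norm on $H^*(E;\C)$ for which $\|C_E\|<\epsilon$.
Gr\"onwall's inequality along rays gives $\|Y_E(t)\|\le A|t|^Be^{\epsilon|t|}$ for $|t|\ge1$ and $|\arg t|\le\pi$, with some constants $A$ and $B$.
The factor $t^{-c_1(E)}$ is a polynomial in $\log t$.
Hence $\|J_E(t)\|\le A'e^{2\epsilon|t|}$ on all of $\C$.
Cauchy's estimate on the circle of radius $m/(2\epsilon)$ now gives $\limsup(m!\,|a_m|)^{1/m}\le2\epsilon$.
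Since $\epsilon$ is arbitrary, this contradicts \eqref{eqn:growth}.
\end{proof}

\begin{remark}
The Gysin sequence \cite[Section~5.2.1]{LJ} shows that a class in $ESH^*(E)$ which is divisible by the equivariant parameter $\mathbf u$ maps to zero in $SH^*(E)$.
Here $\mathbf u$ acts by the algebraic module structure.
By Theorem~\ref{thm:SH}, the image of $1$ in $ESH^*(E)$ is not divisible by $\mathbf u$.
So the existence of a non-divisible class, found for the tautological bundle in \cite[Section~8.3.1]{LJ}, holds for every monotone negative line bundle over a Fano manifold.
\end{remark}

\section{Examples}\label{sec:examples}

\begin{example}[Projective space]
Take $F=\PP^n$ and $L_1=\cO(1)$, so that $\cE=\cO(1)^{\oplus(n+1)}$.
In degree $k$, the cone $K_\beta$ is the whole of $W$, and each weight $1,\dots,k$ occurs $n+1$ times.
Theorem~\ref{thm:multiplicity} gives $G_\beta=1/(k!)^{n+1}$, and hence $T=n+1$.
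So the bounds in Theorems~\ref{thm:eigenvalue} and~\ref{thm:galkin} are sharp.
\end{example}

\begin{example}[Toric manifolds]
Let $F$ be toric, with toric divisors $D_1,\dots,D_{n+s}$, and let $L_1,\dots,L_s$ be a basis of $\operatorname{Pic}(F)\otimes\mathbb{Q}$.
Then \eqref{eqn:atiyah} is the Euler sequence and $\cE\cong\bigoplus_a\cO(D_a)$.
For a free class, Proposition~\ref{prop:factorials} reads
\[
G_\beta\ge\prod_a\frac1{(D_a\cdot\beta)!}.
\]
By Givental's mirror theorem \cite{Givental98}, this is an equality.
Thus the toric formula persists as an inequality on every Fano manifold.
\end{example}

\begin{example}[An unstable manifold]
Let $F=\PP(\cO\oplus\cO(3))$ over $\PP^3$, which is a toric Fano fourfold.
By the toric formula, $d!\,G_d$ is the constant term of $f^d$, where
\[
f=x_1+x_2+x_3+\frac{y^3}{x_1x_2x_3}+y+\frac1y .
\]
So $T$ is at most the value of $f$ at any positive real point.
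At $y=1/2$ and $x_i=2^{-3/4}$, this value is $4\cdot2^{-3/4}+5/2<5$.
Hence $T<n+1$, and the stability hypothesis cannot be dropped from Theorem~\ref{thm:galkin}.
The counterexamples of \cite{HKLS} are bundles of the same form over larger projective spaces.
\end{example}

\end{document}
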